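\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\Gamma}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\gen}[1]{\langle #1\rangle}

\parskip=\smallskipamount

\title[Periodicity and Elementary Equivalence]
{Periodicity Is Not an Elementary Invariant of Finitely Generated Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A group is periodic if each of its elements has finite order. We show that
the first-order theory of a finitely generated group does not determine
whether the group is periodic. For every odd prime $p$ there is a
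$3$-generator $p$-group which is elementarily equivalent to a $3$-generator
group whose center contains a rational vector space of infinite dimension.
Both groups belong to a family of elementarily equivalent groups indexed by
the $2$-adic integers, in which all but countably many members are
$p$-groups. The proof rests on a lifting theorem for products of commutators
in quotients of hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime. A $p$-group is a group, finite or not, in
which the order of each element is a power of $p$. Two groups are
elementarily equivalent if they satisfy the same first-order sentences in
the language of groups. We call a property an \emph{elementary invariant} if
it passes from a finitely generated group to every finitely generated group
elementarily equivalent to it.

A property may be an elementary invariant although no set of sentences
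defines it. Sabbagh and Wilson~\cite{SW} showed that being polycyclic is
such a property. So is hyperbolicity, by theorems of Sela~\cite{Se} in the
torsion-free case and Andr\'e~\cite{An} in general.

We consider the question for periodicity. Without finite generation there is
no difficulty: by compactness every group of unbounded exponent is
elementarily equivalent to a group with an element of infinite order. For
instance the quasicyclic group $\Z(p^\infty)$ is elementarily equivalent to
$\Z(p^\infty)\oplus\Q$~\cite{Sz}. But compactness does not produce finitely
generated models. Nor can an example have bounded exponent, and it cannot be
solvable or linear, since finitely generated periodic groups of those kinds
are finite. As far as we know the question has not been decided before. We
answer it in the negative.

\begin{theorem}\label{th:main}
There are elementarily equivalent $3$-generator groups $H_k$, where
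$k=0,1,2,\ldots,\aleph_0$, such that $H_k$ is a central extension of a
$p$-group by a rational vector space of dimension $k$. In particular $H_0$
is a $p$-group, and all the other $H_k$ have elements of infinite order.
\end{theorem}

\begin{corollary}
Periodicity is not an elementary invariant. Neither is the property of
containing a free abelian group of a given positive rank, finite or
infinite.
\end{corollary}

Indeed a torsion-free abelian subgroup of $H_k$ has a periodic image modulo
the central vector space, and so has rank at most $k$.

The closest earlier work is that of Osin~\cite{Os} and of Kharlampovich,
Miasnikov and Osin~\cite{KMO}. Osin proved that the closure of an
isomorphism class in the space of marked groups contains a comeager set of
elementarily equivalent groups. In~\cite{KMO} this is used to find
$2^{\aleph_0}$ elementarily equivalent central extensions of $\Z^2\wr\Z$
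with kernel of order two. Our groups too are central extensions of a single
group, and they lie in the closure of one isomorphism class. However, Baire
category alone cannot give Theorem~\ref{th:main}. Osin's zero-one law holds
for all sentences of $L_{\omega_1,\omega}$, and one such sentence expresses
periodicity. The groups $H_k$ with $k>0$ lie in the meager set about which
that law says nothing.

All our examples are quotients of one group. To describe it, let $W$ be the
rational vector space with basis $\{e_m\mid m\in\Z\}$. We use additive
notation inside $W$, even when $W$ is a subgroup of a nonabelian group.

\begin{definition}\label{de:admissible}
A group $U$ which contains $W$ as a central subgroup is \emph{admissible} if
the following conditions hold.
\begin{enumerate}
\item\label{it:pgroup} $U/W$ is a $p$-group.
\item\label{it:shift} Some automorphism of $U$ maps $qe_m$ to $qe_{m+1}$ for
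all $q\in\Q$ and $m\in\Z$.
\item\label{it:short} For each $n\ge1$ there is an $\ell$ such that every
element of $W$ which is a product of $n$ commutators in $U$ is a sum of at
most $\ell$ vectors of the form $\pm e_m/n!$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{th:admissible}
There is an admissible group with three generators.
\end{theorem}

We factor out of each coordinate $\Q e_m$ a subgroup which gives $e_m$ a
prescribed order, either a power of $p$ or infinity. Because of
condition~(\ref{it:short}) a sentence cannot tell a very large order from an
infinite one, and because of condition~(\ref{it:shift}) it cannot tell a
sequence of orders from a translate of that sequence. It remains to find two
sequences, one with infinite terms and one without, whose truncations at any
height are translates of each other. Toeplitz sequences~\cite{JK} provide
them.

Section~\ref{se:criterion} carries out this argument and derives
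Theorem~\ref{th:main} from Theorem~\ref{th:admissible}.
Sections~\ref{se:walls} and~\ref{se:lifting} contain the geometry needed for
condition~(\ref{it:short}), and Section~\ref{se:construction} contains the
proof of Theorem~\ref{th:admissible}. In Section~\ref{se:family} we look at
the whole family of groups obtained.

The group $U/W$ is built by the method of Gromov~\cite{Gr} and
Olshanskii~\cite{O2}, in which high powers are killed one at a time in a
hyperbolic group. The idea of making such powers central instead goes back
to Adian~\cite{Ad} and to Ashmanov and Olshanskii~\cite{AO}. Results on
lifting homomorphisms through Burnside and small cancellation quotients are
due to Olshanskii~\cite{O1}, Coulon and Sela~\cite{CS}, and Coulon,
Fournier-Facio and Ho~\cite{CFH}. Our estimate is also akin to the gap
theorem of Calegari and Fujiwara~\cite{CF}. We need a version which allows
torsion and keeps track of the center, so we prove one directly.

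\section{A Criterion for Central Quotients}\label{se:criterion}

In this section $U$ is an admissible group and $\nu_p$ is the $p$-adic
valuation on $\Q$, with $\nu_p(0)=\infty$.

\begin{definition}\label{de:profile}
A \emph{profile} is a function $v:\Z\to\N\cup\{\infty\}$ which takes
arbitrarily large finite values. Profiles $v$ and $v'$ are \emph{similar} if
for every $r\in\N$ there is an $s\in\Z$ such that
\[
\min(v(m+s),r)=\min(v'(m),r)\qquad\text{for all }m\in\Z.
\]
\end{definition}

For a profile $v$ put
\[
K_v=\Bigl\{\sum q_me_m\in W\Bigm| \nu_p(q_m)\ge v(m)\text{ for all }m\Bigr\},
\qquad G(v)=U/K_v.
\]
The central subgroup $W/K_v$ of $G(v)$ is a direct sum with one summand for
each $m$. That summand is $\Q$ if $v(m)=\infty$ and $\Z(p^\infty)$
otherwise. Thus $G(v)$ is a central extension of a $p$-group by a rational
vector space of dimension $\abs{v\inv(\infty)}$.

\begin{lemma}\label{le:split}
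Let $A$ be a divisible central subgroup of a group $E$, and let $B$ be a
divisible subgroup with $A\cap[E,E]\subseteq B\subseteq A$. There is a
subgroup $V$ of $E$ containing $B$ such that for every subgroup $K$ of $A$,
\[
E/K\cong V/(B\cap K)\times A/(B+K).
\]
\end{lemma}

\begin{proof}
As $A\cap B[E,E]=B$, the group $A/B$ embeds in the abelian group $E/B[E,E]$.
Being divisible, it is a direct summand. Hence the natural map $A\to A/B$
extends to a homomorphism $E\to A/B$. Its kernel $V$ satisfies $V\cap A=B$
and $VA=E$.

Let $K$ be given. Since $(B+K)/K$ is divisible, it has a complement
$C\cong A/(B+K)$ in $A/K$. The image of $V$ in $E/K$ is isomorphic to
$V/(B\cap K)$. It meets $A/K$ in $(B+K)/K$, and together with $A/K$ it
generates $E/K$. Therefore $E/K$ is the direct product of this image and the
central subgroup $C$.
\end{proof}

\begin{theorem}\label{th:equivalence}
If $v$ and $v'$ are similar profiles, then $G(v)$ and $G(v')$ are
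elementarily equivalent.
\end{theorem}

\begin{proof}
For each $r$ choose a translate $v_r$ of $v$ with $\min(v_r,r)=\min(v',r)$.
By Definition~\ref{de:admissible}(\ref{it:shift}), $G(v_r)\cong G(v)$. Fix a
nonprincipal ultrafilter on $\N$ and denote ultrapowers by a star. Let
$K\subseteq W^*$ be the ultraproduct of the groups $K_{v_r}$, and let
$K'=K_{v'}^*$. By \L o\'s's theorem $U^*/K$ is elementarily equivalent to
$G(v)$, and $U^*/K'$ to $G(v')$. We will show that $U^*/K\cong U^*/K'$.

Each $\mu=(m_r)\in\Z^*$ determines a vector $e_\mu=(e_{m_r})\in W^*$ and a
coordinate homomorphism $c_\mu:W^*\to\Q^*$. Let $B$ be the set of finite
linear combinations of the $e_\mu$ with coefficients in $\Q$. Both $B$ and
$W^*$ are divisible. An element of $W^*\cap[U^*,U^*]$ is a product of $n$
commutators for some $n$, and so it lies in $B$ by
Definition~\ref{de:admissible}(\ref{it:short}). According to
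Lemma~\ref{le:split} it is enough to prove that
\[
B\cap K=B\cap K'\qquad\text{and}\qquad W^*/(B+K)\cong W^*/(B+K').
\]

Consider $b=q_1e_{\mu_1}+\cdots+q_ke_{\mu_k}$, where the $\mu_j=(m_{j,r})$
are distinct and the $q_j$ are nonzero rationals. We have $b\in K$ exactly
when $v_r(m_{j,r})\le\nu_p(q_j)$ for all $j$ and almost all $r$. Once $r$
exceeds every $\nu_p(q_j)$, replacing $v_r$ by $v'$ does not affect these
inequalities. Hence $B\cap K=B\cap K'$.

Now let $C=W^*/(B+K)$. This group is divisible and has cardinality at most
$2^{\aleph_0}$. It is isomorphic to a direct summand of $W^*/K$, and so by
\L o\'s's theorem it has no element of prime order other than $p$. We claim
that its $p$-rank and its torsion-free rank are both $2^{\aleph_0}$.

Each set $\{m\mid r<v_r(m)<\infty\}$ is infinite, so the ultraproduct
$M\subseteq\Z^*$ of these sets has cardinality $2^{\aleph_0}$. For
$\mu=(m_r)\in M$ write $k_r=v_r(m_r)$ and define
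\[
x_\mu=(p^{k_r-1}e_{m_r}),\qquad y_\mu=(p^{\lfloor k_r/2\rfloor}e_{m_r}).
\]
Note that $px_\mu\in K$. The map $c_\mu$ induces a homomorphism from $C$ to
$\Q^*/(\Q+c_\mu(K))$ which kills $x_\lambda$ and $y_\lambda$ for
$\lambda\ne\mu$. If it killed $x_\mu$, some fixed rational $q$ would satisfy
$\nu_p(q-p^{k_r-1})\ge k_r$, and hence $\nu_p(q)=k_r-1$, for almost all $r$.
If it killed $ny_\mu$ with $n\ge1$, we would obtain in the same way
$\nu_p(q)=\nu_p(n)+\lfloor k_r/2\rfloor$ for almost all $r$. Both are
impossible because $r<k_r<\infty$. Thus the $x_\mu$ give independent elements
of order $p$ in $C$, and the $y_\mu$ give independent elements of infinite
order. The claim is proved.

It follows that $C$ is the direct sum of $2^{\aleph_0}$ copies of
$\Q\oplus\Z(p^\infty)$. The same argument, with $v'$ in place of each $v_r$,
gives the same description of $W^*/(B+K')$.
\end{proof}

We now deduce Theorem~\ref{th:main} from Theorem~\ref{th:admissible}. Let
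$\Z_2$ be the ring of $2$-adic integers and $\nu_2$ its valuation. Choose
$\alpha_1,\alpha_2,\ldots\in\Z_2$ so that $1,\alpha_1,\alpha_2,\ldots$ are
linearly independent over $\Q$, and set
\[
P=\{0\}\cup\{2^k\mid k\ge0\}\cup\{2^k(\alpha_k+j)\mid 1\le j\le k\}.
\]
This is a countable compact set whose only accumulation point is $0$. Put
$d(x)=\sup_{a\in P}\nu_2(x-a)$. Then $d(x)=\infty$ exactly when $x\in P$,
and $\min(d(x),r)$ depends only on $x$ modulo $2^r$. For $\xi\in\Z_2$ define
\[
v_\xi(m)=d(m+\xi),\qquad G_\xi=G(v_\xi).
\]

For every $r$ the dense set $\xi+\Z$ meets the nonempty open set
$2^r\Z_2\setminus P$, on which $r\le d<\infty$. Hence $v_\xi$ is a profile.
Any two profiles $v_\xi$ and $v_\eta$ are similar: in
Definition~\ref{de:profile} take $s\equiv\eta-\xi\pmod{2^r}$. By
Theorem~\ref{th:equivalence} all the groups $G_\xi$ are elementarily
equivalent, and they have three generators if $U$ does.

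The number of infinite terms of $v_\xi$ is $\abs{P\cap(\xi+\Z)}$. It is $0$
when $\xi$ lies outside the countable set $P+\Z$, it is $k$ when
$\xi=2^k\alpha_k$, and it is $\aleph_0$ when $\xi=0$. The corresponding
groups $G_\xi$ are the required $H_k$.

\section{Walls in Hyperbolic Groups}\label{se:walls}

Every element of infinite order in a hyperbolic group lies in a unique
maximal virtually cyclic subgroup. We say that the element is
\emph{primitive} if it generates that subgroup. Fix a hyperbolic group $\G$
and a primitive element $g$.

The left cosets of $\gen g$ will be called \emph{lines}. If $a$ and $b$ lie
on the same line, $b-a$ denotes the integer $m$ with $b=ag^m$. This orders
each line and gives it a metric, and left multiplication preserves both. We
use the following form of a theorem of Bestvina, Bromberg, Fujiwara and
Sisto.

\begin{theorem}[\cite{BBFS}]\label{th:projections}
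There are an integer $\theta\ge0$ and points $\pi_Y(X)\in Y$, one for each
pair of distinct lines $X,Y$, with the following properties.
\begin{enumerate}
\item $\pi_{\gamma Y}(\gamma X)=\gamma\pi_Y(X)$ for all $\gamma\in\G$.
\item\label{it:behrstock} If $X,Y,Z$ are distinct and
$\abs{\pi_Y(X)-\pi_Y(Z)}>\theta$, then $\pi_Z(X)=\pi_Z(Y)$.
\item\label{it:finite} Given $X$ and $Z$, only finitely many other lines $Y$
satisfy $\abs{\pi_Y(X)-\pi_Y(Z)}>\theta$.
\end{enumerate}
\end{theorem}

To obtain this statement, recall that the lines are uniform quasigeodesics
in a Cayley graph of $\G$. As $g$ is primitive, the nearest point projection
of one line to another has uniformly bounded diameter. Hence these
projections satisfy the projection axioms \cite[Proposition~3.1]{BBF}. By
\cite[Theorem~4.1 and Lemma~4.13]{BBFS} they can be replaced equivariantly by
nonempty bounded sets $\pi'_Y(X)\subseteq Y$ for which (\ref{it:behrstock})
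and (\ref{it:finite}) hold, with the diameter of $\pi'_Y(X)\cup\pi'_Y(Z)$ as
the distance. Take $\pi_Y(X)$ to be the least point of $\pi'_Y(X)$.

For $x\in\G$ put $\pi_Y(x)=x$ if $x\in Y$, and $\pi_Y(x)=\pi_Y(x\gen g)$
otherwise. For distinct lines $Y,Z$ we then have
\begin{equation}\label{eq:point}
\abs{\pi_Y(x)-\pi_Y(Z)}>\theta\quad\Longrightarrow\quad\pi_Z(x)=\pi_Z(Y).
\end{equation}
Indeed the conclusion holds by definition if $x\in Y$, the hypothesis fails
if $x\in Z$, and otherwise Theorem~\ref{th:projections} applies.

Say that $Y$ \emph{lies between} $x$ and $y$ if
$\abs{\pi_Y(x)-\pi_Y(y)}>2\theta$. Only finitely many lines do so. For two
distinct such lines write $Y<Z$ if $\pi_Z(Y)=\pi_Z(x)$. The next lemma is a
version for points of results in \cite[Sections~2 and~3]{BBFS}.

\begin{lemma}\label{le:order}
Let $x,y,w\in\G$.
\begin{enumerate}
\item\label{it:order} The relation $<$ is a linear order on the lines between
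$x$ and $y$. If $Y<Z$, then $\pi_Y(Z)=\pi_Y(y)$; thus interchanging $x$ and
$y$ reverses the order.
\item\label{it:two} All but at most two of the lines $Y$ between $x$ and $y$
satisfy $\pi_Y(w)\in\{\pi_Y(x),\pi_Y(y)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y<Z$, then $\abs{\pi_Z(y)-\pi_Z(Y)}>\theta$, and~(\ref{eq:point}) gives
$\pi_Y(Z)=\pi_Y(y)$. In particular $Z<Y$ fails. If $Y<Z$ fails, then
by~(\ref{eq:point}) the point $\pi_Y(Z)$ is within $\theta$ of $\pi_Y(x)$,
and so it is farther than $\theta$ from $\pi_Y(y)$. Two applications
of~(\ref{eq:point}) give first $\pi_Z(Y)=\pi_Z(y)$ and then
$\pi_Y(Z)=\pi_Y(x)$. Hence $Z<Y$.

Suppose that $X<Y<Z$. Then $\pi_Y(X)=\pi_Y(x)$ and $\pi_Y(Z)=\pi_Y(y)$. Thus
$X\ne Z$, and Theorem~\ref{th:projections}(\ref{it:behrstock}) gives
$\pi_Z(X)=\pi_Z(Y)=\pi_Z(x)$. So $X<Z$, which proves~(\ref{it:order}).

In the same situation $\pi_Y(w)$ is farther than $\theta$ from $\pi_Y(X)$ or
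from $\pi_Y(Z)$. In the first case $\pi_X(w)=\pi_X(Y)=\pi_X(y)$, and in the
second $\pi_Z(w)=\pi_Z(Y)=\pi_Z(x)$. Therefore three lines cannot all be
exceptions to~(\ref{it:two}).
\end{proof}

Put $D=\theta+1$. For $h,x\in\G$ let $f_h(x)$ be the integer
$\pi_{h\gen g}(x)-h$.

\begin{definition}
An element $h\in\G$ is a \emph{wall separating} $x$ and $y$ if one of
$f_h(x)$, $f_h(y)$ is at most $-D$ and the other is at least $D$. The set of
these walls is denoted $\Sigma(x,y)$.
\end{definition}

If $h\in\Sigma(x,y)$, the line $h\gen g$ lies between $x$ and $y$. It follows
that $\Sigma(x,y)$ is finite. We order it first by the order of the lines,
and within one line by increasing value of $\abs{f_h(x)}$. Then $\Sigma(y,x)$
is the same set in the reverse order, and left multiplication by $\gamma$ is
an order isomorphism from $\Sigma(x,y)$ to $\Sigma(\gamma x,\gamma y)$. Two
points of one line have the same projection to every other line. Hence for
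$N\ge2D$,
\begin{equation}\label{eq:power}
\Sigma(x,xg^N)=\{xg^j\mid D\le j\le N-D\}.
\end{equation}

\begin{lemma}\label{le:triangle}
For $x,y,w\in\G$ the set $\Sigma(x,y)$ is the disjoint union of
\[
\Sigma_x=\Sigma(x,y)\cap\Sigma(x,w),\qquad
\Sigma_y=\Sigma(x,y)\cap\Sigma(w,y),
\]
and a set of at most $4D$ further walls, which we call singular. Every wall
in $\Sigma_x$ precedes every wall in $\Sigma_y$. The orders which $\Sigma_x$
inherits from $\Sigma(x,y)$ and from $\Sigma(x,w)$ coincide.
\end{lemma}

\begin{proof}
Let $h\in\Sigma(x,y)$ and $Y=h\gen g$. If $\abs{f_h(w)}\ge D$, then $h$
belongs to exactly one of $\Sigma_x$, $\Sigma_y$. Otherwise it belongs to
neither, $\pi_Y(w)$ differs from $\pi_Y(x)$ and $\pi_Y(y)$, and $h$ is at
distance less than $D$ from $\pi_Y(w)$. By
Lemma~\ref{le:order}(\ref{it:two}) this happens for at most $4D$ walls.

Let $h\in\Sigma_x$ and $h'\in\Sigma_y$ lie on the lines $Y$ and $Y'$. If
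$Y=Y'$, then in going from $\pi_Y(x)$ to $\pi_Y(y)$ we meet $h$, $\pi_Y(w)$
and $h'$ in that order. Suppose $Y'<Y$. Then $\pi_Y(Y')=\pi_Y(x)$, and this
point is at distance at least $2D$ from $\pi_Y(w)$. By~(\ref{eq:point}),
$\pi_{Y'}(w)=\pi_{Y'}(Y)=\pi_{Y'}(y)$, contrary to $h'\in\Sigma(w,y)$. So $h$
precedes $h'$ in all cases. The last assertion holds because the rule which
compares two walls refers only to $x$.
\end{proof}

\section{Lifting Products of Commutators}\label{se:lifting}

We keep $\G$, $g$ and $D$ as in the previous section. Let $E\to\G$,
$a\mapsto\bar a$, be an epimorphism, and let $U$ be a normal subgroup of $E$.
Let $\rho\in U$ satisfy $\bar\rho=g^N$ with $N>38D$, and assume that $\rho$
commutes with every $c\in E$ such that $\bar c\in\gen g$. Write $R$ for the
normal closure of $\rho$ in $E$. In this section commutators are commutators
of elements of $U$, whereas conjugates are conjugates by elements of $E$.

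\begin{theorem}\label{th:lifting}
Let $z$ be a central element of $U$ with $\bar z=1$. Suppose that
\begin{equation}\label{eq:congruence}
z\equiv[a_1,b_1]\cdots[a_n,b_n]\,\omega_1^{c_1}\cdots\omega_l^{c_l}\pmod R,
\end{equation}
where $n,l\ge0$, the $a_i$, $b_i$ and $\omega_j$ lie in $U$, and the $c_j$
lie in $E$.
\begin{enumerate}
\item\label{it:bound} The element $z$ is a product of $n$ commutators,
conjugates of $\omega_1,\ldots,\omega_l$, and $k$ conjugates of $\rho^{\pm1}$,
where
\begin{equation}\label{eq:bound}
k(N-38D)\le48Dn+36Dl+\sum_{j=1}^l\abs{\Sigma(1,\bar\omega_j)}.
\end{equation}
\item\label{it:exact} If $l=0$ and $N>(38+48n)D$, then
$z=[a_1',b_1']\cdots[a_n',b_n']$ for some $a_i'\in a_iR$ and $b_i'\in b_iR$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S_0$ be a compact connected oriented surface of genus $n$ with $l+1$
boundary circles. The congruence~(\ref{eq:congruence}) defines a homomorphism
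$\psi:\pi_1(S_0)\to U/R$ which sends the standard generators to the classes
of the $a_i$, the $b_i$, the $\omega_j^{c_j}$ and $z\inv$. We keep the base
point on the last boundary circle.

By a \emph{diagram} we mean a surface $S$, obtained by removing from $S_0$
the interiors of $k\ge0$ disjoint discs which avoid $\partial S_0$, together
with a homomorphism $\phi:\pi_1(S)\to U$ lifting $\psi$. We require that
$\phi$ send the old oriented boundary circles to conjugates of
$\omega_1,\ldots,\omega_l$ and to $z\inv$, and each new one to a conjugate of
$\rho^{\pm1}$. The new circles will be called \emph{holes}. Diagrams exist,
since~(\ref{eq:congruence}) becomes an equality when its right side is
multiplied by suitable conjugates of $\rho^{\pm1}$.

Choose a diagram with $k$ as small as possible. It suffices to
prove~(\ref{eq:bound}) for this $k$. Indeed the defining relation of
$\pi_1(S)$ then gives~(\ref{it:bound}). Under the hypotheses
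of~(\ref{it:exact}) we get $k=0$, so that $\phi$ lifts $\psi$ on $S_0$
itself. We may therefore assume $k\ge1$.

Triangulate $S$ with one vertex on each boundary circle and no other
vertices, allowing identifications among the sides and corners of a triangle.
By the Euler characteristic there are $4n+3k+3l-1$ triangles. Lift the
triangulation to the universal cover $\tilde S$.

We label the vertices of $\tilde S$ by elements of $E$. For each boundary
circle of $S$ pick a vertex $\tilde o$ above it, and let $\beta\in\pi_1(S)$
be the deck transformation which moves $\tilde o$ one edge forward along
$\partial\tilde S$. Write $\phi(\beta)=cuc\inv$, where $c\in E$ and $u$ is
the element $\omega_j$, $z\inv$ or $\rho^{\pm1}$ belonging to the circle. Set
$\Phi(\gamma\tilde o)=\phi(\gamma)c$ for $\gamma\in\pi_1(S)$. Then
$\Phi(b)=\Phi(a)u$ whenever $(a,b)$ is a positively oriented boundary edge
above this circle. Let $\bar\Phi$ be the resulting labeling by elements of
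$\G$.

On each edge $(a,b)$ of $\tilde S$ mark one point for each wall in
$\Sigma(\bar\Phi(a),\bar\Phi(b))$, in order. Whenever a wall is marked on two
sides of a triangle, join the two marks by an arc cutting off their common
corner. By Lemma~\ref{le:triangle} the arcs in a triangle can be drawn
disjoint, and at most $12D$ marks on its sides, the singular ones, are left
unjoined. All this can be done equivariantly, and so it descends to $S$. The
arcs fit together into disjoint embedded paths and circles, which we call
\emph{tracks}; a mark which meets no arc counts as a track of length zero.

By~(\ref{eq:power}) each hole carries $N-2D+1$ marks. Follow the track from
such a mark until it reaches $\partial S$ again, or until it is about to enter
a triangle in which its mark is singular. Different starting marks lead to
different endings. There are at most $12D(4n+3k+3l)$ endings of the second
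kind, and the old boundary circles carry $\sum_j\abs{\Sigma(1,\bar\omega_j)}$
marks. So~(\ref{eq:bound}) follows if no track joins two marks on holes.

Suppose that a track $\tau$ does. Lift it to $\tilde S$. All marks on the
lift belong to one wall $h$, and the lift runs from a positively oriented
boundary edge $(a,b)$ to another, $(a',b')$, where
\[
\Phi(b)=\Phi(a)\rho^{\varepsilon},\qquad
\Phi(b')=\Phi(a')\rho^{\varepsilon'},\qquad
\varepsilon,\varepsilon'\in\{1,-1\}.
\]
By~(\ref{eq:power}) both $\bar\Phi(a)$ and $\bar\Phi(a')$ lie on the line
$h\gen g$. Hence $\Phi(a)\inv\Phi(a')$ commutes with $\rho$, and
$f_h\circ\bar\Phi$ changes by $\varepsilon N$ and $\varepsilon'N$ along the
two edges.

The function $f_h\circ\bar\Phi$ has opposite signs at the two ends of each
edge crossed by the lifted track. Consecutive edges share a vertex, so the
sign is the same at all the ends to the left of the track. The track enters
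$\tilde S$ through $(a,b)$ and leaves through $(a',b')$; thus $a$ and $a'$
are on opposite sides of it. It follows that $\varepsilon'=-\varepsilon$. In
particular $\tau$ joins two different holes.

Let $\beta$ and $\beta'$ be the deck transformations which move $a$ to $b$
and $a'$ to $b'$. Then
\[
\phi(\beta')=\Phi(a')\rho^{-\varepsilon}\Phi(a')\inv
=\Phi(a)\rho^{-\varepsilon}\Phi(a)\inv=\phi(\beta)\inv.
\]
A regular neighborhood of the union of $\tau$ and the two holes is a pair of
pants. Its third boundary curve represents $\beta\beta'$, up to conjugation
and inversion, and so $\phi$ kills that curve. Remove the pair of pants from
$S$ and put in its place the disc which the curve bounds in $S_0$. The
restriction of $\phi$ to the rest of $S$ extends over the disc, and it still
lifts $\psi$. We have a diagram with $k-2$ holes, contrary to the choice of
$k$.
\end{proof}

\section{The Admissible Group}\label{se:construction}

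Besides Theorem~\ref{th:lifting} we need the basic theorem on killing a high
power in a hyperbolic group. It is due to Gromov~\cite{Gr},
Olshanskii~\cite{O2} and Delzant~\cite{De}; see also~\cite{Co}. In general the
exponent must be chosen so that $\gen{g^N}$ is normal in the maximal virtually
cyclic subgroup containing $g$. For primitive $g$ this is no restriction.

\begin{theorem}\label{th:quotient}
Let $g$ be a primitive element of a hyperbolic group $\G$ which is not
virtually cyclic. For all sufficiently large $N$ the quotient of $\G$ by the
normal closure of $g^N$ is hyperbolic. Each element of finite order in the
quotient is the image of an element of finite order or of a conjugate of a
power of $g$.
\end{theorem}

Let $F$ be the free group of rank three. It has an automorphism with no
nontrivial periodic conjugacy class, and the corresponding semidirect product
$\G_0=F\rtimes\gen t$ is a torsion-free hyperbolic group~\cite{BF,Br}. Let
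$t$ act on $W$ by $te_mt\inv=e_{m+1}$, and put
\[
U_0=F\times W,\qquad E_0=U_0\rtimes\gen t.
\]
We will choose elements $w_i\in F$ and powers $N_i$ of $p$, for $i\ge1$. Given
these, let
\[
\rho_i=(w_i^{N_i},-e_0/i!)\in U_0,
\]
let $E_i$ be the quotient of $E_0$ by the normal closure of
$\rho_1,\ldots,\rho_i$, and let $U_i$ be the image of $U_0$ in $E_i$. Thus
$E_i/U_i\cong\Z$, and in $U_i$ we have
\begin{equation}\label{eq:relation}
t^mw_i^{N_i}t^{-m}=e_m/i!\qquad\text{for all }m\in\Z.
\end{equation}
The left side belongs to the image of $F$. The choices will be made so that
the following conditions hold at each stage $i$.
\begin{enumerate}
\item[(a)] $W$ embeds in $E_i$.
\item[(b)] $\G_i=E_i/W$ is hyperbolic, and the order of each of its elements
is infinite or a power of $p$.
\item[(c)] If $1\le n\le i$, $z\in W$ and $z=[a_1,b_1]\cdots[a_n,b_n]$ in
$U_i$, then the $a_j$ and $b_j$ have preimages in $U_{i-1}$ which satisfy the
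same equation.
\end{enumerate}
They hold at stage $0$. Write $Q_i=U_i/W$. This is a quotient of $F$, and it
is the kernel of the map $\G_i\to\Z$.

\begin{lemma}\label{le:primitive}
Suppose that \textup{(a)--(c)} hold at stages $0,\ldots,i$. Then $Q_i$ has
elements of infinite order. Each of them is a power of an element of $Q_i$
which is primitive in $\G_i$.
\end{lemma}

\begin{proof}
The group $Q_0=F$ is infinite. If $i\ge1$ and $Q_i$ were finite, the kernel of
$F\to Q_i$ would be finitely generated. But its image in $U_i$ is a subgroup
of $W$ which by~(\ref{eq:relation}) contains every $e_m$. Hence $Q_i$ is an
infinite subgroup of a hyperbolic group, and so it has an element of infinite
order.

Next, two commuting elements of $Q_i$ generate a cyclic group. Indeed they
have preimages in $U_i$ whose commutator lies in $W$. By repeated use of~(c)
they have such preimages in $F\times W$. The $F$-components of the latter
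commute, and therefore generate a cyclic group.

Now let $a\in Q_i$ have infinite order, and let $L$ be the maximal virtually
cyclic subgroup of $\G_i$ containing $a$. The image of $L$ in $\Z$ is finite,
so $L\subseteq Q_i$. There is a finite normal subgroup of $L$ with quotient
infinite cyclic or infinite dihedral. Each element of that finite subgroup
commutes with a nontrivial power of $a$, and so is trivial by the preceding
paragraph. Since $p$ is odd, (b) rules out the dihedral group. Thus $L$ is
infinite cyclic, and a generator of $L$ is the required element.
\end{proof}

Fix an enumeration of $F$, and suppose that stage $i-1$ has been reached. Take
the first element of $F$ whose image in $Q_{i-1}$ has infinite order. By
Lemma~\ref{le:primitive} there is one, and its image is a power of a primitive
element $g_i\in Q_{i-1}$. Let $w_i\in F$ be a preimage of $g_i$, and let $D_i$
be the constant of Section~\ref{se:walls} for $\G_{i-1}$ and $g_i$. The group
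$\G_{i-1}$ is not virtually cyclic, as it maps onto $\Z$ with infinite kernel.
Choose for $N_i$ a power of $p$ which is large enough for
Theorem~\ref{th:quotient} and satisfies
\[
N_i>(38+48i)D_i.
\]

The preimage of $\gen{g_i}$ in $E_{i-1}$ is the abelian group $\gen{w_i}W$.
Hence Theorem~\ref{th:lifting} applies to $E_{i-1}\to\G_{i-1}$, $U_{i-1}$ and
the image of $\rho_i$, with any $z\in W$. Its second part with $n=0$
gives~(a), and with $1\le n\le i$ it gives~(c). Condition~(b) follows from
Theorem~\ref{th:quotient}. This finishes the induction.

Let $U$ be the direct limit of the groups $U_i$. By~(a) it contains $W$ as a
central subgroup.

\begin{lemma}\label{le:short}
$U$ satisfies condition~\textup{(\ref{it:short})} of
Definition~\ref{de:admissible}.
\end{lemma}

\begin{proof}
Fix $n\ge1$, and let $z\in W$ be a product of $n$ commutators in $U$. Then it
is such a product in some $U_i$ with $i\ge n$, and so by~(c) in $U_n$.

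We claim that for $0\le j\le n$ there is a number $\ell_j$, independent of
$z$, such that in $U_j$ the element $z$ is a product of $n$ commutators
followed by at most $\ell_j$ conjugates, under $E_j$, of the elements
$\rho_{j+1}^{\pm1},\ldots,\rho_n^{\pm1}$. We may take $\ell_n=0$. Suppose the
claim holds for some $j\ge1$. The expression for $z$ gives a congruence of the
form~(\ref{eq:congruence}) in $U_{j-1}$, modulo the normal closure of
$\rho_j$. In it $l\le\ell_j$, and the elements $\omega_1,\ldots,\omega_l$
come from a fixed finite set. So the right side of~(\ref{eq:bound}) is
bounded independently of $z$, and
Theorem~\ref{th:lifting}(\ref{it:bound}) gives the claim for $j-1$.

Apply the projection $F\times W\to W$ to the expression obtained for $j=0$.
It kills commutators, and it sends each conjugate of $\rho_i^{\pm1}$ to a
vector $\mp e_m/i!$. As $i\le n$, it follows that $z$ is a sum of at most
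$n!\,\ell_0$ vectors $\pm e_m/n!$.
\end{proof}

The remaining requirements of Theorem~\ref{th:admissible} are quickly checked.
The vectors $e_m/i!$ generate $W$, so by~(\ref{eq:relation}) the image of $F$
is all of $U$. Thus $U$ has three generators. The $i$th element in the
enumeration of $F$ has finite order in $Q_i$, and by~(b) that order is a power
of $p$. Hence $U/W$ is a $p$-group. Finally conjugation by $t$ induces an
automorphism of $U$ which shifts the basis of $W$. This proves
Theorem~\ref{th:admissible}, and with it Theorem~\ref{th:main}.

\section{Generic Members of the Family}\label{se:family}

We return to the groups $G_\xi$ of Section~\ref{se:criterion}, formed from the
group $U$ just constructed. Each is a quotient of $F$ and so is a point of the
space of marked groups. In that space a sequence converges when membership of
each fixed element of $F$ in the kernels is eventually constant.

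\begin{theorem}\label{th:family}
The map $\xi\mapsto G_\xi$ embeds $\Z_2$ in the space of marked groups. Its
image is a Cantor set of elementarily equivalent groups, in which every
isomorphism class is dense. The nonperiodic members form a countable dense
subset. The other members are $p$-groups, and they fall into $2^{\aleph_0}$
isomorphism classes.
\end{theorem}

\begin{proof}
Whether a given element of $U$ lies in $K_{v_\xi}$ depends only on
$\min(v_\xi,r)$ for a suitable $r$, hence only on $\xi$ modulo $2^r$. So the
map is continuous. If $K_{v_\xi}=K_{v_\eta}$, then $d(x+\xi)=d(x+\eta)$ for
all $x\in\Z$, and by continuity for all $x\in\Z_2$. Then $P$ is invariant under
translation by $\xi-\eta$. As $P$ has just one accumulation point, $\xi=\eta$.
Since $\Z_2$ is compact, the map is an embedding.

Elementary equivalence was proved in Section~\ref{se:criterion}. Isomorphism
classes are dense because $G_{\xi+1}\cong G_\xi$. The group $G_\xi$ is
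nonperiodic when $\xi$ lies in the countable dense set $P+\Z$, and otherwise it
is a $p$-group. A countable group has only countably many generating triples,
so each isomorphism class accounts for only countably many $\xi$.
\end{proof}

Thus periodicity holds in this family generically and with Haar probability
one, but not everywhere, while each first-order sentence holds everywhere or
nowhere. Our groups contain nontrivial divisible subgroups and so are not
residually finite. We do not know whether a finitely generated periodic group
can be elementarily equivalent to a finitely generated group with a nonabelian
free subgroup.

\end{document}
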